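\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Archimedean Heights on $U(2r-1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G18; Secondary 11F27, 11F67, 22E45}

\begin{document}
\maketitle

\begin{abstract}
When the root number is $-1$, the Rallis inner product formula is expected to give way to a formula for a central derivative as a height of special cycles. We prove the archimedean local identity behind this formula for unitary groups of every even size and for all weights. It was known for trivial coefficients, and for general coefficients on curves. We construct Green currents with coefficients from joint harmonics in the Fock model, and show that their star product is the derivative of a Whittaker function. Holomorphic projection then gives the canonical height. For spherical coefficients we evaluate this height as a determinant of Legendre functions.
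\end{abstract}

\section{Introduction}

A formula for a special value of an automorphic $L$-function is assembled from local identities. At the archimedean places these identities depend on the weight, and a formula known in the lowest weight reaches other motives only after a new local computation.

For central values on unitary groups the relevant formula is the Rallis inner product formula, studied in \cite{HLS}. Its archimedean term is a zeta integral of joint harmonics. This was computed for all discrete series of $U(2,1)$ by D.~Liu \cite{L}, with a view to applications to Shimura varieties, and for holomorphic discrete series in \cite{LiL, EL}. The present paper treats the companion problem for central derivatives, where Shimura varieties enter the formula itself.

We recall the setting, following \cite{K, Y1, LL}. Let $\pi$ be a cuspidal representation of $U(r,r)$ whose archimedean components are holomorphic discrete series, and suppose that its standard $L$-function has root number $-1$. Put $m=2r$. The doubling method expresses $L'(\frac12,\pi)$ through the central derivative of an incoherent Eisenstein series on $U(m,m)$. The arithmetic inner product formula predicts that this derivative is a height pairing of special cycles of codimension $r$ on a ball quotient of dimension $m-1$. The comparison is made one Fourier coefficient at a time. If the index $T$ has signature $(m-1,1)$ at a real place, the derivative falls on the Whittaker function at that place, and one must identify the result with an archimedean height.

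For trivial coefficients this \emph{archimedean arithmetic Siegel--Weil formula} is due to Kudla \cite{K} for curves, and in general to Y.~Liu \cite{Y1} and Garcia--Sankaran \cite{GS}; see \cite{BY} for orthogonal groups. It is an input to the theorem of Li--Liu \cite{LL}, which concerns $\pi$ of the lowest weight. For other weights the cycles have coefficients in a variation of Hodge structure, as in the work of Gross--Zagier \cite{GZ} and S.~Zhang \cite{Zh} on modular curves. Recently Y.~Liu \cite{Y2} proved an averaged formula for general weights on Shimura curves, that is, for $r=1$; see also \cite{Y3}. To our knowledge the case of nontrivial coefficients was open for every $r\geq2$.

The main results can be stated as follows; full definitions are in Sections 2--4. Let $V$ be a hermitian space of signature $(m-1,1)$, and $D$ the ball of negative lines in $V$. Let $E$ be the irreducible representation of $U(V)$ of highest weight
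\[
\lambda=(\mu_1,\ldots,\mu_r,-\nu_r,\ldots,-\nu_1),
\]
where $\mu,\nu$ are partitions. A tuple $x\in V^r$ with positive definite Gram matrix $T(x)$ defines a sub-ball $D_x$. The weights above are exactly those for which $E$ has a nonzero vector fixed by the stabilizer of $x$. Let $\cV$ be the space of equivariant harmonic polynomials $v:V^r\to E$, with its representation $\rho$ of $GL_r(\C)$. The weighted special cycle is $\delta(x,v)=\delta_{D_x}\otimes v(x)$. On the analytic side, $w(T;v,v';Y_1,Y_2)$ denotes the normalized central derivative of the Whittaker function attached to $v,v'\in\cV$. Here $Y_1,Y_2$ are positive definite $r\times r$ matrices.

\begin{theorem}\label{main}
Let $r$ and $\lambda$ be arbitrary. Let $x,y\in V^r$ satisfy $T(x),T(y)>0$, and assume that the Gram matrix $T$ of $(x,y)$ is non-singular.

(1) There are explicit Green currents $\xi(x,v;Y)$ for $\delta(x,v)$ whose star product is
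\[
\xi(x,v;Y_1)*\xi(y,v';Y_2)=w(T;v,v';Y_1,Y_2).
\]

(2) The equation $dd^cg+\delta(x,v)=0$ has a solution that is tame in the sense of Section 2.2. The height $h(x,v;y,v')=\int_{D_y}\la g,v'(y)\ra$ is the same for all tame solutions. It is the holomorphic projection of $w$: for every $Y_2$,
\[
h(x,v;y,v')=\int_{Y>0}w(T;\rho(Y)\mathcal C^{-1}v,v';Y,Y_2)\,e^{-2\tr T(x)Y}dY,
\]
where $\mathcal C=\int_{Y>0}\rho(Y)e^{-2\tr T(x)Y}dY$.

(3) Suppose that $\mu=\nu$, that $v$ is $U(r)$-invariant, and that $T=\left[\begin{smallmatrix}1&Z^*\\Z&1\end{smallmatrix}\right]$. Let $c_1>1>c_2\geq\cdots\geq c_r$ be the eigenvalues of $Z^*Z$, and put $l_j=\mu_j+r-j$. Then
\[
h(x,v;y,v)=\frac{\gamma_v}{\prod_{i<j}(c_i-c_j)}
\det\begin{bmatrix}
2Q_{l_1}(2c_1-1)&\cdots&2Q_{l_r}(2c_1-1)\\
P_{l_1}(2c_2-1)&\cdots&P_{l_r}(2c_2-1)\\
&\cdots&\\
P_{l_1}(2c_r-1)&\cdots&P_{l_r}(2c_r-1)
\end{bmatrix}.
\]
Here $P_l,Q_l$ are the Legendre functions. The constant $\gamma_v$ is the one for which the same expression, with $P_l$ in place of $2Q_l$, equals $\la v(x),v(y)\ra$.
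\end{theorem}

For $r=1$, part (3) gives the higher Green function $2Q_l$ of \cite{GZ}. For $r\geq2$ it appears to be new even when $\lambda=0$. For instance, $r=2$ and $v=1$ give
\[
h=\log\frac{c_1}{c_1-1}-\frac1{c_1-c_2}.
\]
If $\mu_r+\nu_r>2r-2$, we also show that the archimedean height pairing on a compact ball quotient is the sum of these local heights (Theorem D). We do not treat the finite places or the modularity of generating series, so the arithmetic inner product formula itself is not proved here.

The paper is organized as follows. Section 2 fixes notation and recalls the Fock model. Section 3 constructs the Green currents. Their curvature forms are the unitary analogues of the forms of Funke--Millson \cite{FM}, which extend those of Kudla--Millson \cite{KM}. The key step is a $dd^c$-transgression with coefficients, generalizing the one in \cite{GS}. The idea of removing the curvature by averaging and theta dichotomy comes from \cite{Y2}. In Section 4 we find a differential equation for $w$. The strategy follows \cite{GS}, and a congruence between Gaussian moments lets us handle all weights at once. Section 5 contains the main results, Theorems A to D.

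\section{Preliminaries}

\subsection{Weights and joint harmonics}

Let $V=\C^m$ with the form $(x,y)=y^*Jx$, where $J=\mathrm{diag}(1,\ldots,1,-1)$, and let $G=U(V)$. Let $V^+$ be the same space with $J=1$. A $k$-tuple of vectors is an $m\times k$ matrix $x$, and $T(x)=x^*Jx$. We write $x_+$ for its first $m-1$ rows and $u=(u_j)$ for its last row. The symbol $|\cdot|$ denotes the Euclidean norm, and $|\lambda|=|\mu|+|\nu|$.

Realize $E$ in the traceless tensors of $V^{\otimes|\mu|}\otimes\overline V^{\otimes|\nu|}$, with the induced $G$-invariant hermitian form $\la\cdot,\cdot\ra$. Let $\cV$ be the space of $G$-equivariant maps $v:V^r\to E$, polynomial in $x$ and $\bar x$, such that
\begin{equation}\label{harm}
\sum_{\alpha=1}^mJ_{\alpha\alpha}\frac{\partial^2v}{\partial x_{\alpha j}\partial\bar x_{\alpha k}}=0,\qquad 1\leq j,k\leq r.
\end{equation}
By \cite{KV}, the substitution $v(x,\bar x)\mapsto v(xa_1,\bar x\bar a_2)$ makes $\cV$ the irreducible representation $\tau_\mu\boxtimes\bar\tau_\nu$ of $GL_r(\C)^2$. Here $\tau_\mu$ is the polynomial representation of highest weight $\mu$. Put $(\rho(a)v)(x)=v(xa)$, and fix an inner product on $\cV$ invariant under $U(r)^2$. Then $\rho(a)^*=\rho(a^*)$.

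For $v,v'\in\cV$, invariant theory gives a polynomial $P=P_{v,v'}$ on $m\times m$ hermitian matrices with
\[
\la v(x),v'(y)\ra=P(T(x,y)).
\]
Equation (\ref{harm}) translates into differential equations for $P$ that do not involve $J$. Hence $P(X^*X)$ is a harmonic function of $X\in M_m(\C)$.

\subsection{Special cycles and currents}

For $z\in D$, consider the circle that acts by $e^{i\theta}$ on $z$ and trivially on $z^\perp$. Let $E_z^{p,-p}$ be the subspace on which it acts by $e^{ip\theta}$. This defines a complex variation of Hodge structure on $D$ \cite{Z}. The form $\la\cdot,\cdot\ra$ has sign $(-1)^p$ on $E^{p,-p}$. Changing these signs, and using an invariant metric on $D$, gives a pointwise norm $\|\cdot\|$ on $E$-valued forms.

An $(a,b)$-form with values in $E^{p,-p}$ has \emph{type} $(a+p,b-p)$. The flat differential splits as $d=d'+d''$, with summands of types $(1,0)$ and $(0,1)$. We put $dd^c=\frac{i}{2\pi}d'd''$. This operator is formally self-adjoint for the sesquilinear pairing $\int_D\la\beta_1\wedge\beta_2\ra$.

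Let $x\in V^r$ with $T(x)>0$, and put $D_x=\{z\in D:z\perp x\}$. Along $D_x$ the vector $v(x)$ lies in $E^{0,0}$, so $\delta(x,v)$ is a closed current of type $(r,r)$. Represent points of $D$ by vectors with $(z,z)=-1$, and set
\[
R_x(z)=\sum_j|(z,x_j)|^2,\qquad \vartheta(R)=R^{1/2-r}(1+R)^{-1/2}.
\]
A form $\beta$ is \emph{$x$-tame} if it is smooth outside $D_x$ and $\|\beta\|\ll\vartheta(R_x)$. Such a form is locally integrable, and we regard it as a current. A pair $(x,y)$ is \emph{separated} if $T(x),T(y)>0$ and $x^\perp\cap y^\perp$ is positive definite. The pairs in Theorem \ref{main} are separated, since there $x^\perp\cap y^\perp=0$.

\begin{lemma}\label{int}
Let $(x,y)$ be separated. Then $R_x+R_y\asymp|z|^2$ on $D$. The function $\vartheta(R_x)$ is integrable on $D_y$, and $\vartheta(R_x)\vartheta(R_y)$ is integrable on $D$. These statements hold locally uniformly in $(x,y)$.
\end{lemma}

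\begin{proof}
The hermitian form $R_x+R_y$ does not vanish at any nonzero $z$ with $(z,z)\leq0$. This gives the first claim. The second follows because $|z|^{-2r}$ is integrable on a ball of dimension $r-1$.

For the third, assume $T(y)=1$. By symmetry it suffices to treat the region $R_x\geq R_y$, where $\vartheta(R_x)\ll|z|^{-2r}$. Write $z=\sqrt{1+R}\,z'+\sqrt R\,e$, with $z'\in D_y$, $e$ a unit vector in the span of $y$, and $R=R_y$. Then $|z|^2\asymp(1+R)|z'|^2$, and the volume element is a multiple of
\begin{equation}\label{vol}
R^{r-1}(1+R)^{r-1}\,dR\,de\,dz'.
\end{equation}
So the integral is bounded by a multiple of $\int_0^\infty R^{-1/2}(1+R)^{-3/2}dR$.
\end{proof}

\begin{lemma}\label{stokes}
Let $(x,y)$ be separated, and let $\beta_1,\beta_2$ be currents of type $(r-1,r-1)$ with
\[
dd^c\beta_1+\delta(x,v)=\varphi_1,\qquad dd^c\beta_2+\delta(y,v')=\varphi_2,
\]
where $\varphi_1,\varphi_2$ are smooth. Assume that $\beta_1,\varphi_1$ are $x$-tame and that $\beta_2,d'\beta_2,d''\beta_2,\varphi_2$ are $y$-tame. Then
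\[
\beta_1*\beta_2:=\int_{D_y}\la\beta_1,v'(y)\ra+\int_D\la\varphi_1\wedge\beta_2\ra
=\int_{D_x}\la v(x),\beta_2\ra+\int_D\la\beta_1\wedge\varphi_2\ra .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function on $\mathbb R$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi_k=\chi(\log|z|^2-k)$. The forms $d\chi_k$ and $dd^c\chi_k$ are uniformly bounded, and their supports leave every compact set. Since $\beta_1,\beta_2$ have disjoint singular supports,
\[
\int_D\la\beta_1\wedge dd^c(\chi_k\beta_2)\ra=\int_D\la dd^c\beta_1\wedge\chi_k\beta_2\ra .
\]
Let $k\to\infty$. By Lemma \ref{int} and dominated convergence, the terms containing a derivative of $\chi_k$ tend to zero and the others converge.
\end{proof}

\subsection{The Fock model}

Let $z_0\in D$ be the last coordinate line and $K$ its stabilizer. A $G$-equivariant family of $E$-valued forms, indexed by $x\in V^r$, is determined by its value at $z_0$. This value is a $K$-equivariant function of $x$. Note that $R_x(z_0)=|u|^2$.

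From now on $\alpha$ runs from $1$ to $m-1$. The elementary matrices $X_{\alpha m}$ form a basis of the holomorphic tangent space at $z_0$, with dual basis $dz_\alpha$. Define the following operators, where forms multiply on the left:
\[
\eta_j=\sum_\alpha\bar x_{\alpha j}dz_\alpha,\qquad
\iota_j=\sum_\alpha dz_\alpha\frac{\partial}{\partial x_{\alpha j}},\qquad
\Delta=\sum_{\alpha,j}\frac{\partial^2}{\partial x_{\alpha j}\partial\bar x_{\alpha j}}.
\]
The conjugates of the first two are $\bar\eta_j$ and $\bar\iota_j$. On values at $z_0$ we have $d'=\nabla'+\bar\theta$ and $d''=\nabla''+\theta$. Here $\theta=\sum dz_\alpha X_{\alpha m}$ and $\bar\theta=\sum d\bar z_\alpha X_{m\alpha}$ act through $E$, while
\[
\nabla'=-\sum_j\Big(u_j\iota_j+\eta_j\frac{\partial}{\partial\bar u_j}\Big)
\]
and $\nabla''$ is its conjugate. A map $v\in\cV$ is a family of flat sections, so
\begin{equation}\label{theta}
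\theta v=\sum_j(u_j\iota_j+\eta_j\partial_{\bar u_j})v,\qquad
\bar\theta v=\sum_j(\bar u_j\bar\iota_j+\bar\eta_j\partial_{u_j})v .
\end{equation}

For a polynomial $F$ in $x,\bar x$, put
\[
[F]=e^{-2|u|^2}e^{-\Delta/2}F.
\]
Since $e^{\Delta/2}\bar x_{\alpha j}e^{-\Delta/2}=\bar x_{\alpha j}+\frac12\partial/\partial x_{\alpha j}$, we get
\begin{equation}\label{nabla}
\nabla'[F]=\Big[\sum_j\big(2u_j\eta_j-(\eta_j+\tfrac12\iota_j)\partial_{\bar u_j}\big)F\Big],
\end{equation}
together with the conjugate formula for $\nabla''$.

Let $G'=U(r,r)$, with Siegel parabolic subgroup $MN$ and maximal compact subgroup $K'=U(r)\times U(r)$. Let $\omega$ and $\omega^+$ be its Weil representations on the Schwartz spaces of $V^r$ and $(V^+)^r$, formed with the trivial splitting character. In both,
\[
\omega(n(b)m(a))f(x)=|\det a|^me^{i\tr bT(x)}f(xa).
\]
If $F$ depends only on $x_+,\bar x_+$, then $[F]e^{-\tr T(x)}$ is the Hermite function corresponding to $F$ in the Fock model of $\omega$. On it $(k_1,k_2)\in K'$ acts by
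\begin{equation}\label{kprime}
F(x,\bar x)\mapsto(\det k_1\det\bar k_2)^{r-1}F(xk_1,\bar x\bar k_2).
\end{equation}
For $\omega^+$ and the functions $Fe^{-|x|^2}$ with $F$ harmonic in the sense of (\ref{harm}), the same formula holds with exponent $r$; see \cite{KV} or \cite[Section 2]{L}. We also use theta dichotomy \cite{P}: an irreducible $(\mathfrak g',K')$-module is a quotient of the Fock module for exactly one signature of total size $m$.

\section{Green currents from the Weil representation}

\subsection{Transgression}

Write $F^0$ for the restriction of $F$ to $u=0$. Put
\[
\Phi=\prod_{j=1}^r\eta_j\bar\eta_j,\qquad \Phi_j=\prod_{k\neq j}\eta_k\bar\eta_k,\qquad\Phi'=\sum_j\Phi_j .
\]
Define equivariant families of types $(r,r)$ and $(r-1,r-1)$ by their values at $z_0$:
\[
\varphi(x,v)=\Big(\frac i\pi\Big)^r[v^0\Phi],\qquad \psi(x,v)=\Big(\frac i\pi\Big)^{r-1}[v^0\Phi'].
\]
For $Y=aa^*>0$, put $\varphi(x,v;Y)=\varphi(xa,\rho(a)^{-1}v)$, and define $\psi(x,v;Y)$ in the same way. These do not depend on the choice of $a$, because $\Phi$, $\Phi'$, $\Delta$ and $|u|$ are invariant under $U(r)$. We write $t$ for the scalar matrix $Y=t\cdot1$.

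\begin{proposition}\label{trans}
One has $t\dfrac{d}{dt}\varphi(x,v;tY)=-dd^c\psi(x,v;tY)$.
\end{proposition}

\begin{proof}
We may take $Y=1$ and $t=1$. We have $\varphi(x,v;t)=t^{-|\lambda|/2}\varphi(\sqrt t\,x,v)$, and $v^0\Phi$ is homogeneous of degree $|\lambda|+2r$. So the left side is
\begin{equation}\label{euler}
\Big(\frac i\pi\Big)^r\big[(r+\tfrac12\Delta-2|u|^2)(v^0\Phi)\big].
\end{equation}

Note that $\eta_k\Phi_j=\bar\eta_k\Phi_j=0$ for $k\neq j$. By (\ref{theta}) and (\ref{nabla}),
\[
d''[v^0\Phi']=[F_1+F_2],\qquad F_1=2\sum_j\bar u_jv^0\bar\eta_j\Phi_j,\quad F_2=\sum_j(\partial_{\bar u_j}v)^0\eta_j\Phi_j .
\]
The same remark gives $\bar\theta F_1=0$ and $\nabla'[F_2]=0$. With $\varpi=\sum dz_\alpha\wedge d\bar z_\alpha=\iota_j\bar\eta_j$, formula (\ref{nabla}) gives
\[
\nabla'[F_1]=\Big[(4|u|^2-2r)v^0\Phi-\sum_j(\iota_jv^0)\bar\eta_j\Phi_j-v^0\varpi\Phi'\Big].
\]
Differentiate the second identity of (\ref{theta}) in $\bar u_j$. By (\ref{harm}) we have $\sum_j(\partial_{u_j}\partial_{\bar u_j}v)^0=\Delta v^0$, so
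\[
\bar\theta F_2=\sum_j(\bar\iota_jv^0)\eta_j\Phi_j-(\Delta v^0)\Phi .
\]
On the other hand, the Leibniz rule gives
\[
\Delta(v^0\Phi)=(\Delta v^0)\Phi+\sum_j(\iota_jv^0)\bar\eta_j\Phi_j-\sum_j(\bar\iota_jv^0)\eta_j\Phi_j+v^0\varpi\Phi'.
\]
Therefore $d'd''[v^0\Phi']=[(4|u|^2-2r-\Delta)(v^0\Phi)]$. Comparing with (\ref{euler}) proves the claim.
\end{proof}

\subsection{Green currents}

By (\ref{nabla}), each covariant derivative raises the degree in $x_+$ and the degree in $u$ by at most one. Hence for $k\geq0$ there is an exponent $n$ such that, at $z_0$, for all $x$ and all $t\geq1$,
\begin{equation}\label{bound}
\|\nabla^k\psi(x,v;t)\|\ll\|v\|\,t^{r-1+k/2}\,(1+|x_+|+\sqrt t\,|u|)^n\,e^{-2t|u|^2}.
\end{equation}
The same bound holds for $\varphi$, with $r$ in place of $r-1$. Recall that $|x_+|^2=\tr T(x)+|u|^2$. For $T(x)>0$ define
\[
\xi(x,v;Y)=\int_1^\infty\psi(x,v;tY)\frac{dt}t .
\]

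\begin{proposition}\label{green}
The forms $\xi$, $d'\xi$ and $d''\xi$ are $x$-tame, and
\[
dd^c\xi(x,v;Y)+\delta(x,v)=\varphi(x,v;Y).
\]
\end{proposition}

\begin{proof}
Take $Y=1$. Tameness follows from (\ref{bound}). By Proposition \ref{trans}, it remains to show that $\varphi(x,v;t)\to\delta(x,v)$ as $t\to\infty$. Locally uniformly on $D$,
\[
\varphi(x,v;t)=e^{-2tR_x}\big((i/\pi)^rt^rv^0\Phi+O(t^{r-1})\big).
\]
For a local choice of $z$, the functions $\zeta_j=(z,x_j)$ are coordinates transverse to $D_x$, and $R_x=\sum|\zeta_j|^2$. Along $D_x$ we have $\eta_j=d\zeta_j$ and $v^0=v(x)$. Since $\frac i\pi\int_\C te^{-2t|\zeta|^2}d\zeta\wedge d\bar\zeta=1$, the limit is $\delta(x,v)$.
\end{proof}

\subsection{Holomorphic projection}

Fix $x$ with $T(x)>0$, and let $\mathcal C$ be the positive operator of Theorem \ref{main}. For a function $F(v;Y)$ that is linear in $v$, put
\[
F^\natural(v)=\int_{Y>0}F(\rho(Y)\mathcal C^{-1}v;Y)\,e^{-2\tr T(x)Y}dY .
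\]
If $F$ does not depend on $Y$, then $F^\natural=F$. The construction is compatible with $(x,v)\mapsto(xa,\rho(a)^{-1}v)$, so in the next two proofs we take $T(x)=1$. The map $a\mapsto aa^*$ sends Lebesgue measure on $M_r(\C)$ to a multiple of $dY$. Thus, up to a constant and with $v_0=\mathcal C^{-1}v$,
\begin{equation}\label{avg}
\varphi^\natural(x,v)=\int_{M_r(\C)}\varphi(xa,\rho(a^*)v_0)\,e^{-2|a|^2}da .
\end{equation}

\begin{proposition}\label{vanish}
One has $\varphi^\natural(x,v)=0$.
\end{proposition}

\begin{proof}
By equivariance it suffices to evaluate at $z_0$. Let $x^+=2^{-1/2}\left[\begin{smallmatrix}1\\1\end{smallmatrix}\right]\in(V^+)^r$, so that $T(x^+)=1$. For Schwartz functions $f$ on $V^r$ and $f^+$ on $(V^+)^r$, put
\[
B(f,f^+)=\int_{N\backslash G'}\omega(g)f(x)\,\overline{\omega^+(g)f^+(x^+)}\,dg
=\int_{K'}\int_{M_r(\C)}\omega(k)f(xa)\,\overline{\omega^+(k)f^+(x^+a)}\,da\,dk .
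\]
The second expression uses $m=2r$. It shows that $B$ is a continuous $G'$-invariant pairing. The Fock module of $\omega^+$ is a direct sum of irreducible unitary modules. By dichotomy, none of them is a quotient of the Fock module of $\omega$. So $B$ vanishes on Fock vectors.

For $e\in\cV$, let $f_e$ be a fixed scalar component of $\varphi(\cdot,e)e^{-\tr T(\cdot)}$ at $z_0$. For $X\in(V^+)^r$ with upper and lower square blocks $X',X''$, put
\[
f_e^+(X)=\la(\tau_\mu(X')\otimes\bar\tau_\nu(X''))e,v_0\ra\,e^{-|X|^2}.
\]
The polynomial factor is harmonic, being holomorphic in $X'$ and antiholomorphic in $X''$. The form $\Phi$ contributes the character $\det k_1\det\bar k_2$ to (\ref{kprime}). Hence both $e\mapsto f_e$ and $e\mapsto f_e^+$ are $K'$-maps from the irreducible representation $(\tau_\mu\otimes\det^r)\boxtimes(\bar\tau_\nu\otimes\overline{\det}{}^r)$.

Let $e_i$ be an orthonormal basis of $\cV$. By Schur orthogonality, $B(f_e,f_e^+)=0$ gives
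\[
\int\sum_if_{e_i}(xa)\,\overline{\la\rho(a)e_i,v_0\ra}\,e^{-|a|^2}da=0 .
\]
Since $\sum_i\overline{\la\rho(a)e_i,v_0\ra}e_i=\rho(a^*)v_0$, this is the chosen component of (\ref{avg}).
\end{proof}

Put $g(x,v)=\xi^\natural(x,v)$ and $\kappa=r+\frac12(\mu_r+\nu_r)$.

\begin{proposition}\label{canon}
The forms $g$, $d'g$ and $d''g$ are $x$-tame, and $dd^cg(x,v)+\delta(x,v)=0$. If $k/2<\kappa-r+1$, then
\begin{equation}\label{gbound}
\|\nabla^kg(x,v)\|\ll\int_1^\infty t^{r-1+k/2}(1+tR_x)^{-\kappa}\frac{dt}t .
\end{equation}
The integrals defining $g$ and $\varphi^\natural$ converge absolutely, and the integrals of the norms are $\ll\vartheta(R_x)$.
\end{proposition}

\begin{proof}
Work at $z_0$, and write $R=|u|^2$. Up to a constant,
\[
g(x,v)=\int_1^\infty\int_{M_r(\C)}\psi(xa,\rho(a^*)v_0;t)\,e^{-2|a|^2}da\,\frac{dt}t .
\]
Let $L=(1+tu^*u)^{1/2}$. Then $|a|^2+t|ua|^2=|La|^2$ and $|x_+a|\leq|La|$. Apply (\ref{bound}) and substitute $a=L^{-1}a'$. The Jacobian is $(1+tR)^{-r}$. Every coordinate of a weight of $\tau_\mu$ is at least $\mu_r$, and likewise for $\nu$, so
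\[
\|\rho(L^{-1})\|\leq(1+tR)^{-(\mu_r+\nu_r)/2}.
\]
The remaining integral over $a'$ is bounded. This proves (\ref{gbound}). The same argument at $t=1$ bounds the integral of $\|\varphi\|$ by $(1+R)^{-\kappa}$. As $\kappa\geq r$, the right side of (\ref{gbound}) is $\ll\vartheta(R)$ for $k=0,1$.

The inner integral is a Gaussian integral of a polynomial. Evaluating it and putting $q=1/t$ gives
\[
g(x,v)=\int_0^1(q+R)^{-r}\,Q\Big(q,x_+,\bar x_+,\frac{u^*u}{q+R}\Big)dq
\]
for a polynomial $Q$. Thus $g$ is smooth outside $D_x$. The equation for $dd^cg$ follows by applying $\natural$ to Proposition \ref{green} and using Proposition \ref{vanish}.
\end{proof}

\section{Derivatives of Whittaker functions}

\subsection{Definition and decay}

In this section $b,S,T,U,Y$ are $m\times m$ hermitian matrices. Fix dual measures $dT$ and $db$, and write $\widehat F(T)=\int F(b)e^{-i\tr Tb}db$. For $P=P_{v,v'}$ and $Y>0$, put
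\[
f_P(b+iY)=\int_{S>0}P(S)e^{i\tr(b+iY)S}dS,
\]
\[
W_T(Y,s)=\int f_P(b+iY)\Big(\frac{\det Y}{|\det(b+iY)|^2}\Big)^se^{-i\tr Tb}\,db .
\]
We read the last integral as the Fourier transform of a tempered distribution, so it is entire in $s$. On non-singular $T$ it agrees with the usual analytic continuation from $\mathrm{Re}\,s\gg0$ (cf.\ \cite{Sh}).

For $Y=\mathrm{diag}(Y_1,Y_2)$ this is, up to a constant and an automorphy factor, the Whittaker function of the standard section attached to the Schwartz function $P(X^*X)e^{-|X|^2}$ on $(V^+)^m$. The constant is chosen so that $W_T(Y,0)=P(T)e^{-\tr TY}$ for $T>0$.

Let $\mathcal O$ be the set of $T$ of signature $(m-1,1)$. On $\mathcal O$ we have $W_T(Y,0)=0$, and we define
\[
w(T;v,v';Y_1,Y_2)=w(T;Y)=e^{\tr TY}\frac{\partial}{\partial s}W_T(Y,s)\Big|_{s=0}.
\]
For now this is a distribution on $\mathcal O$. If $Y_j=a_ja_j^*$ and $a=\mathrm{diag}(a_1,a_2)$, the substitution $b\mapsto aba^*$ gives
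\begin{equation}\label{cov}
w(T;v,v';Y_1,Y_2)=w(a^*Ta;\rho(a_1)^{-1}v,\rho(a_2)^{-1}v';1,1).
\end{equation}

We use the Paley--Wiener--Schwartz theorem for tubes \cite{V}. It says that a holomorphic function of moderate growth on $\{b+iY:Y>0\}$ is the Laplace transform of a tempered distribution supported on the closed positive cone. In particular, such a function of $b+iY$ has Fourier transform zero on $\mathcal O$. Now $|\det(b+iY)|^2=\det(Y-ib)\det(Y+ib)$, and the first factor is holomorphic in $b+iY$. Hence on $\mathcal O$
\begin{equation}\label{wft}
e^{-\tr TY}w(T;Y)=-\big(f_P(b+iY)\log\det(Y+ib)\big)^{\wedge}(T).
\end{equation}

\begin{lemma}\label{decay}
As $t\to\infty$, $w(\cdot\,;tY)$ tends to $0$ as a distribution on $\mathcal O$.
\end{lemma}

\begin{proof}
Write $-\log\det(Y+ib)=\mathcal L(e^{-\tr U(Y+ib)})$, where $\mathcal L$ is a tempered distribution in $U$ supported on $U\geq0$. For $\chi\in C_c^\infty(\mathcal O)$, formula (\ref{wft}) gives
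\[
\int\chi(T)w(T;tY)dT=\mathcal L\big(e^{-2t\tr UY}H(U)\big),\qquad H(U)=\int_{S>0}P(S)\chi(S-U)dS .
\]
The function $H$ is smooth, and its derivatives have polynomial growth. It vanishes near $U=0$, because the support of $\chi$ is compact and misses the closed positive cone. So the right side tends to zero.
\end{proof}

\subsection{A differential equation}

For a polynomial $F$ on $M_{k\times m}(\C)$, let $\EE^k_\Sigma[F]$ be its mean for the Gaussian density proportional to $e^{-\tr\Sigma^{-1}X^*X}$. This is a polynomial in $\Sigma$, and we extend it to all complex $\Sigma$. If $\Delta$ is the sum of the operators $\partial^2/\partial X_{ij}\partial\bar X_{ij}$, then
\begin{equation}\label{wick}
\EE^k_\Sigma[e^{-\Delta/2}F]=\EE^k_{\Sigma-1/2}[F].
\end{equation}
A polynomial on hermitian matrices is evaluated at $X^*X$. We write $\adj$ for the adjugate matrix.

\begin{lemma}\label{cong}
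For every polynomial $P$,
\[
\EE_\Sigma^{m-1}[P\cdot\tr\adj]\equiv(m-1)!\,\tr(\adj\Sigma)\,\EE^m_\Sigma[P]\pmod{\det\Sigma}.
\]
\end{lemma}

\begin{proof}
The polynomial $\det$ is irreducible, and the positive semidefinite matrices of rank $m-1$ are Zariski dense in its zero set. It therefore suffices to prove equality for such $\Sigma$. After a unitary change of basis, $\Sigma=\mathrm{diag}(\Sigma_0,0)$ with $\Sigma_0>0$. Then $X^*X=\mathrm{diag}(S_0,0)$ and $\tr\adj(X^*X)=\det S_0$.

For $k\geq m-1$ rows, $S_0$ has density proportional to $(\det S_0)^{k-m+1}e^{-\tr\Sigma_0^{-1}S_0}$. So multiplication by $\det S_0$ replaces $k=m-1$ by $k=m$. The constant is the mean of $\det S_0$ for $k=m-1$, which is $(m-1)!\det\Sigma_0$.
\end{proof}

For $X=(x,y)\in V^m$, consider the form of top degree
\[
\Psi(X;Y)=\la\psi(x,v;Y_1)\wedge\varphi(y,v';Y_2)\ra+\la\varphi(x,v;Y_1)\wedge\psi(y,v';Y_2)\ra .
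\]
If $X$ is invertible, then $\int_D\Psi(X;Y)$ converges by (\ref{bound}) and depends continuously on $T=T(X)\in\mathcal O$.

\begin{proposition}\label{ode}
On $\mathcal O$ one has $\displaystyle t\frac d{dt}w(T;tY)=-\int_D\Psi(X;tY)$.
\end{proposition}

\begin{proof}
By (\ref{cov}) we may take $Y=1$ and $t=1$. Put
\[
\Sigma=(1-ib)^{-1},\qquad A=(1+ib)(1-ib)^{-1}=2\Sigma-1 .
\]
Polynomials in $\Sigma$ have Fourier transform zero on $\mathcal O$.

\emph{Step 1.} Let $\partial_b$ denote the derivative in $b$ in the direction of the identity matrix. The operator $\partial_t-i\partial_b$ kills $f_P(b+it)$. At $t=1$ it sends $\log\det(t+ib)$ to $2\tr(1+ib)^{-1}=m+\tr A^{-1}$. Under the Fourier transform it becomes $\partial_t+\tr T$. So (\ref{wft}) gives
\begin{equation}\label{step1}
e^{-\tr T}\frac d{dt}w(T;t)\Big|_{t=1}=-\big(f_P(b+i)\tr A^{-1}\big)^\wedge(T).
\end{equation}

\emph{Step 2.} Let $\mathrm{vol}=\prod_\alpha\frac i2dz_\alpha\wedge d\bar z_\alpha$. At $z_0$ we have $\la v^0(x),v'^0(y)\ra=P(X_+^*X_+)$. The sum of the squared absolute values of the maximal minors of $X_+$ is $\tr\adj(X_+^*X_+)$. Hence, at $z_0$,
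\[
\Psi(X;1)=(2/\pi)^{m-1}F(X)\,\mathrm{vol},\qquad F(X)=e^{-2|u|^2}e^{-\Delta/2}\big((P\cdot\tr\adj)(X_+^*X_+)\big).
\]
Here $u$ and $\Delta$ refer to all $m$ columns. Integrate over $u$ and $X_+$ separately, and use (\ref{wick}):
\[
I(b):=\int_{M_m(\C)}F(X)e^{-\tr(1-ib)T(X)}dX=\pi^{m^2}\frac{(\det\Sigma)^m}{\det A}\,\EE^{m-1}_{A/2}[P\cdot\tr\adj].
\]
Let $C_m\,dS$ be the image of $dX$ under $X\mapsto X^*X$. Since $P(X^*X)$ is harmonic, (\ref{wick}) gives
\[
C_mf_P(b+i)=\pi^{m^2}(\det\Sigma)^m\,\EE^m_\Sigma[P]=\pi^{m^2}(\det\Sigma)^m\,\EE^m_{A/2}[P].
\]
Also $\tr\adj(A/2)=2^{1-m}\det A\,\tr A^{-1}$. By Lemma \ref{cong}, $I(b)$ differs from
\[
2^{1-m}(m-1)!\,C_m\,f_P(b+i)\tr A^{-1}
\]
by a polynomial in $\Sigma$.

\emph{Step 3.} By Fourier inversion, $\widehat I$ is the density of the image of $F(X)e^{-\tr T(X)}dX$ under $X\mapsto T(X)$. On invertible matrices, the fibres of this map are the left $G$-orbits. Both $dX$ and $dT$ are multiplied by $|\det a|^{2m}$ under $X\mapsto Xa$, so the measure on the fibres can be computed at $X=1$. There $M_m(\C)$ is the orthogonal sum of $\mathrm{Lie}(G)$ and $J\cdot\mathrm{Herm}_m$, and the differential is $JB\mapsto2B$ on the second summand.

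This description holds equally for $J=1$. So, with one and the same constant $C'$, the fibre integral of a $K$-invariant function is $C'$ times an integral against $\mathrm{vol}$, over $D$ for $V$ and over $\mathbb P^{m-1}$ for $V^+$. The volume of $\mathbb P^{m-1}$ is $\pi^{m-1}/(m-1)!$, whence $C'=(m-1)!\,\pi^{1-m}C_m$. It follows that
\[
\widehat I(T)=2^{1-m}(m-1)!\,C_m\,e^{-\tr T}\int_D\Psi(X;1).
\]
Comparing with Step 2 and (\ref{step1}) finishes the proof.
\end{proof}

\section{Explicit values of heights}

We now prove the main results. Theorems A, B and C are the three parts of Theorem \ref{main}.

\begin{thmA}
Assume that $T(x),T(y)>0$ and that $T=T(x,y)$ is non-singular. Then $w$ is continuous near $T$, and
\[
w(T;v,v';Y_1,Y_2)=\xi(x,v;Y_1)*\xi(y,v';Y_2).
\]
\end{thmA}

\begin{proof}
Use the subscripts $1$ and $2$ for the forms attached to $(x,v;tY_1)$ and $(y,v';tY_2)$. Put
\[
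S(t)=\xi_1*\xi_2=\int_{D_y}\la\xi_1,v'(y)\ra+\int_D\la\varphi_1\wedge\xi_2\ra .
\]
By (\ref{bound}), there is an $\epsilon>0$ such that for $t\geq1$
\[
\|\xi_1\|+t^{-r}\|\varphi_1\|\ll e^{-\epsilon tR_x}\vartheta(R_x),\qquad\|\xi_2\|\ll e^{-\epsilon tR_y}\vartheta(R_y).
\]
Since $R_x+R_y$ is bounded below, Lemma \ref{int} shows that $S(t)\to0$, locally uniformly in $T$.

Bounds of the same kind justify differentiating under the integrals. We have $t\frac d{dt}\xi_j=-\psi_j$, so Proposition \ref{trans} gives
\[
-tS'(t)=\int_{D_y}\la\psi_1,v'(y)\ra+\int_D\la dd^c\psi_1\wedge\xi_2\ra+\int_D\la\varphi_1\wedge\psi_2\ra .
\]
Apply Lemma \ref{stokes} with $\beta_1=\psi_1$, $\beta_2=\xi_2$ and the zero cycle in the first place. It shows that the first two terms add up to $\int_D\la\psi_1\wedge\varphi_2\ra$. Thus $tS'(t)=-\int_D\Psi(X;tY)$. By Proposition \ref{ode}, the distribution $w(T;tY)-S(t)$ is independent of $t$. By Lemma \ref{decay} it is zero.
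\end{proof}

\begin{thmB}
Let $(x,y)$ be separated, and let $g$ be any $x$-tame current of type $(r-1,r-1)$ with $dd^cg+\delta(x,v)=0$. Then
\[
h(x,v;y,v')=\int_{D_y}\la g,v'(y)\ra
\]
does not depend on $g$. If $T=T(x,y)$ is non-singular, then for every $Y_2>0$
\[
h(x,v;y,v')=\int_{Y>0}w(T;\rho(Y)\mathcal C^{-1}v,v';Y,Y_2)\,e^{-2\tr T(x)Y}dY,
\]
and the integral converges absolutely.
\end{thmB}

\begin{proof}
Such currents exist by Proposition \ref{canon}. Lemma \ref{stokes}, with $\beta_1=g$ and $\beta_2=g(y,v')$, gives
\begin{equation}\label{sym}
\int_{D_y}\la g,v'(y)\ra=\int_{D_x}\la v(x),g(y,v')\ra .
\end{equation}
The right side does not involve $g$.

Now apply $\natural$ to Theorem A in the variables $(v;Y_1)$. Fubini's theorem applies by Proposition \ref{canon} and Lemma \ref{int}. The result is
\[
\int_{D_y}\la g(x,v),v'(y)\ra+\int_D\la\varphi^\natural(x,v)\wedge\xi(y,v';Y_2)\ra ,
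\]
and the second term vanishes by Proposition \ref{vanish}.
\end{proof}

Next let $\mu=\nu$, let $v$ span the $U(r)$-invariant line of $\cV$, and let $T(x)=T(y)=1$. The eigenvalues of $Z^*Z$, for $Z=y^*Jx$, satisfy $c_1\geq1\geq c_2\geq\cdots\geq c_r\geq0$. The pair is separated when $c_1>1$. On that set $h=h(x,v;y,v)$ is a continuous function of $c=(c_i)$. We extend it symmetrically in $c_2,\ldots,c_r$. Put
\[
\mathsf D(c)=\prod_{i<j}(c_i-c_j),\qquad L_i=\frac{\partial}{\partial c_i}c_i(c_i-1)\frac{\partial}{\partial c_i}.
\]

We recall the formulas of Berezin--Karpelevich for complex Grassmannians \cite{Ho}. They are algebraic identities, so they hold for our real form. On functions of $c$, the Casimir operator $\Omega$ of $G$ acts as $\mathsf D^{-1}(\sum_iL_i)\mathsf D$, up to scaling and an additive constant. The radial part of the invariant measure is a multiple of $\mathsf D(c)^2dc$. The spherical function of $E$ is
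\begin{equation}\label{sph}
\la v(x),v(y)\ra=p(c)=\gamma_v\,\frac{\det\big(P_{l_j}(2c_i-1)\big)}{\mathsf D(c)},\qquad l_j=\mu_j+r-j .
\end{equation}

\begin{thmC}
For $c_1>1$ one has
\[
h(x,v;y,v)=\int_0^1p(q,c_2,\ldots,c_r)\prod_{j=2}^r\frac{q-c_j}{c_1-c_j}\cdot\frac{dq}{c_1-q}.
\]
\end{thmC}

By (\ref{sph}) and Neumann's integral $2Q_l(2c-1)=\int_0^1P_l(2q-1)\frac{dq}{c-q}$, the right side is the expression in Theorem \ref{main}(3). Denote it by $h^\circ$.

\begin{proof}
Put $\varepsilon=c_1-1$. We establish three properties of $h$, and then show that they determine it.

\emph{Step 1: a bound.} After changing the frames by $U(r)$, we may write
\[
x_1=\sqrt{c_1}\,y_1+\sqrt\varepsilon\,e_1,\qquad x_j=\sqrt{c_j}\,y_j+\sqrt{1-c_j}\,e_j\quad(j\geq2).
\]
Here $e_1,\ldots,e_r$ is an orthonormal basis of $y^\perp$ with $e_1$ negative. Write the points of $D_y$ as $z=\sum z_je_j$ with $z_1>0$. The invariant measure is Lebesgue measure in $(z_2,\ldots,z_r)\in\C^{r-1}$, and
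\begin{equation}\label{Rx}
R_x=\varepsilon+\sum_{j\geq2}(c_1-c_j)|z_j|^2 .
\end{equation}
The norm of $v(y)$ is constant on $D_y$. Integrating (\ref{gbound}) over $D_y$, with $k=0$ and $\kappa$ replaced by $r$, gives
\begin{equation}\label{hbound}
|h|\prod_{j\geq2}(c_1-c_j)\ll\int_1^\infty\frac{dt}{t(1+t\varepsilon)}=\log\frac{c_1}{c_1-1},
\end{equation}
uniformly in $c$.

\emph{Step 2: the singularity.} Fix $c_2,\ldots,c_r<1$ and let $\varepsilon\to0$. By Lemma \ref{stokes} and (\ref{sym}),
\[
h=\int_{D_y}\la\xi(x,v;1),v(y)\ra+\int_D\la\varphi(x,v;1)\wedge g(y,v)\ra .
\]
At $\varepsilon=0$ the space $x^\perp\cap y^\perp$ is a negative line. So the estimates of Lemma \ref{int} hold uniformly outside a compact subset of $D$, and the second term stays bounded.

At the point $z=e_1$, the restrictions to $D_y$ are $\eta_1=0$ and $\eta_j=\sqrt{1-c_j}\,dz_j$ for $j\geq2$. By (\ref{Rx}) and Laplace's method, uniformly for small $\varepsilon$,
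\[
\int_{D_y}\la\psi(x,v;t),v(y)\ra=e^{-2t\varepsilon}\Big(\la v(\tilde x),v(y)\ra\prod_{j\geq2}\frac{1-c_j}{c_1-c_j}+O(t^{-1/2})\Big),
\]
where $\tilde x$ is the projection of $x$ to $e_1^\perp$. Integrating against $dt/t$ gives
\begin{equation}\label{log}
h=\big(p(1,c_2,\ldots,c_r)+o(1)\big)\log(1/\varepsilon).
\end{equation}

\emph{Step 3: the differential equation.} Let $\Omega_E$ be the eigenvalue of $\Omega$ on $E$. By Kuga's lemma \cite[II.2]{BW}, $\Omega-\Omega_E$ acts on $E$-valued forms as a multiple of the Hodge Laplacian $\square=2(d''d''^*+d''^*d'')$. Let $\Lambda$ be contraction with the K\"ahler form. The K\"ahler identity $[\Lambda,d']=id''^*$ \cite{Z} shows that $\square\beta$ is a constant multiple of $\Lambda dd^c\beta$, modulo the images of $d'$ and $d''$. By Stokes' theorem and types, compactly supported forms in these images integrate to zero against $v(y)$ on $D_y$.

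Take $\beta=\chi_kg(x,v)$, with $\chi_k$ as in Lemma \ref{stokes}. Let $h_k(\gamma)=\int_{D_{\gamma y}}\la\beta,v(\gamma y)\ra$, for $\gamma\in G$ with $(x,\gamma y)$ separated. Then $(\Omega-\Omega_E)h_k$ is a multiple of $\int_{D_{\gamma y}}\la\Lambda dd^c\beta,v(\gamma y)\ra$. Outside $D_x$, every term of $dd^c\beta$ contains a derivative of $\chi_k$. By Proposition \ref{canon} and Lemma \ref{int}, this integral tends to zero and $h_k\to h$, locally uniformly. Hence $\Omega h=\Omega_Eh$ in the sense of distributions on the set $c_1>1$.

\emph{Step 4: uniqueness.} For integers $n_2>\cdots>n_r\geq0$, put
\[
A_n=\det\big(P_{n_i}(2c_j-1)\big)_{2\leq i,j\leq r},\qquad
f_n(c_1)=\int_{[0,1]^{r-1}}\mathsf D\,(h-h^\circ)\,A_n\,dc_2\cdots dc_r .
\]
If $r=1$, read this as $f=h-h^\circ$. For $\chi\in C_c^\infty(1,\infty)$, the function $\mathsf D^{-1}\chi(c_1)A_n$ is smooth on $G$. It is invariant under the stabilizers of the spans of $x$ and $y$, whose product acts properly on the set $c_1>1$. So we may test the equation of Step 3 against it.

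The function $h^\circ$ satisfies the same radial equation, because $Q_l$ and $P_l$ satisfy the same Legendre equation. We obtain
\[
L_1f_n=\Big(\sum_jl_j(l_j+1)-\sum_in_i(n_i+1)\Big)f_n\qquad\text{on }(1,\infty).
\]
It is clear from its integral formula that $h^\circ$ also satisfies (\ref{hbound}) and (\ref{log}). Therefore $f_n=O(1/c_1)$ as $c_1\to\infty$, and by dominated convergence $f_n=o(\log(1/\varepsilon))$ as $\varepsilon\to0$.

The second estimate forces $f_n$ to be a multiple of a Legendre function $P_e(2c_1-1)$, where $e\geq-\frac12$ or $\mathrm{Re}\,e=-\frac12$. No such function is $O(1/c_1)$ at infinity, so $f_n=0$. The $A_n$ are complete among antisymmetric functions on $[0,1]^{r-1}$. Hence $h=h^\circ$.
\end{proof}

Finally we pass to compact quotients, with $\lambda$, $v$ and $v'$ again arbitrary. Let $\Gamma\subset G$ be a torsion-free cocompact lattice. Let $x,y\in V^r$ satisfy $T(x),T(y)>0$, and denote their stabilizers by $\Gamma_x,\Gamma_y$. Assume that $\Gamma_x\backslash D_x$ and $\Gamma_y\backslash D_y$ are compact, as they are for rational tuples on a compact unitary Shimura variety. The sum
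\[
Z(x,v)=\sum_{\gamma\in\Gamma/\Gamma_x}\delta(\gamma x,v)
\]
is a cycle on $\Gamma\backslash D$ with coefficients in $E$.

\begin{thmD}
Assume that $\mu_r+\nu_r>2r-2$ and that $T(\gamma x,y)$ is non-singular for all $\gamma\in\Gamma$. Then there is an integrable current $g$ of type $(r-1,r-1)$ on $\Gamma\backslash D$, of class $C^2$ outside the support of $Z(x,v)$, with $dd^cg+Z(x,v)=0$. For every such $g$,
\[
\int_{\Gamma_y\backslash D_y}\la g,v'(y)\ra=\sum_{\gamma\in\Gamma_y\backslash\Gamma/\Gamma_x}h(\gamma x,v;y,v').
\]
The sum converges absolutely, and its terms are given by Theorem B.
\end{thmD}

\begin{proof}
By (\ref{vol}), the number of $\gamma\in\Gamma/\Gamma_x$ with $R_{\gamma x}(z)\leq R$ is $O((1+R)^{m-1})$, uniformly in $z$. The hypothesis says that $\kappa>m-1$. In particular $\kappa>r$, so (\ref{gbound}) gives $\|\nabla^kg(x,v)\|\ll R_x^{-\kappa}$ for $k\leq2$ and $R_x\geq1$. Hence
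\[
g_x=\sum_{\gamma\in\Gamma/\Gamma_x}g(\gamma x,v)
\]
converges in $L^1(\Gamma\backslash D)$, and in $C^2$ outside the cycle. It satisfies the required equation. Define $g_y$ in the same way.

The two cycles have disjoint supports. If $g$ is another solution, then
\[
\int_{\Gamma_y\backslash D_y}\la g-g_x,v'(y)\ra=-\int_{\Gamma\backslash D}\la(g-g_x)\wedge dd^cg_y\ra=-\int_{\Gamma\backslash D}\la dd^c(g-g_x)\wedge g_y\ra=0 .
\]
Each $(\gamma x,y)$ is a basis of $V$, so $\Gamma_y$ acts freely on $\Gamma/\Gamma_x$. Unfolding the integral of $g_x$ gives the formula.
\end{proof}

\end{document}
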